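\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{thmpinned}{Theorem~\ref{thm:pinned}}
\newtheorem*{thmlamination}{Theorem~\ref{thm:lamination}}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\newtheorem*{coratoroidal}{Corollary~\ref{cor:atoroidal}}
\newtheorem*{corthirds}{Corollary~\ref{cor:thirds}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bdry}{\partial}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\univ}{\mathrm{univ}}
\newcommand{\geo}{\mathrm{geo}}
\DeclareMathOperator{\nbhd}{\mathcal{N}}

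\begin{document}

\title{Homology spheres and non-integral Dehn surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homology $3$-sphere is obtained by $1/q$-surgery, $|q|\geq 4$, on only finitely many hyperbolic knots in $S^3$. Cooper and Lackenby proved this for $|q|>22$, and it is false for $|q|=1$. The proof finds an essential lamination in the knot exterior whose degeneracy locus crosses the longitude. After surgery, the dual knot is the core of a complementary region with at least three cusps, and a closed hyperbolic manifold has only finitely many hyperbolic knots of this kind. When the homology sphere contains no incompressible torus, the finiteness holds among all knots. The cases $|q|=2,3$ are left open.
\end{abstract}

\maketitle

\section{Introduction}
For a slope $p/q$, Dehn surgery assigns to each knot $K$ in $S^3$ a closed $3$-manifold $S^3_{p/q}(K)$. Hayden, Piccirillo, and Wakelin have shown that this assignment is never injective \cite{hpw}. For integral slopes it is not even finite-to-one: Osoinach twisted along an annulus to find infinitely many knots with the same $0$-surgery \cite{osoinach}, and such families exist for every integer \cite{ajlo}. In this paper we take up the question of whether this can happen for non-integral slopes when the resulting manifold is a homology sphere, that is, when the slope is $1/q$.

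Cooper and Lackenby proved that a closed $3$-manifold arises by $p/q$-surgery with $|q|>22$ from only finitely many hyperbolic knots \cite{cl}. Their argument needs the surgery slope to be long on a cusp. Zung used pseudo-Anosov flows to prove finiteness for many non-integral slopes, but only among fibered hyperbolic knots \cite[Theorem C]{zung}. We assume nothing about the length of the slope or about fibering. In section~\ref{sec:surgery} we prove the following.

\begin{thm}\label{thm:main}
Let $M$ be a homology $3$-sphere. There are only finitely many pairs $(K,q)$ such that $K$ is a hyperbolic knot in $S^3$, $|q|\geq 4$, and $S^3_{1/q}(K)\cong M$.
\end{thm}

\begin{cor}\label{cor:atoroidal}
Let $M$ be a homology $3$-sphere that contains no incompressible torus. Then only finitely many knots in $S^3$ have a $1/q$-surgery, $|q|\geq 4$, homeomorphic to $M$.
\end{cor}

For $|q|=3$ the same conclusion holds if the surgeries of both signs are prescribed.

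\begin{cor}\label{cor:thirds}
Let $M_+$ and $M_-$ be homology $3$-spheres. Only finitely many hyperbolic knots $K$ in $S^3$ satisfy both $S^3_{1/3}(K)\cong M_+$ and $S^3_{-1/3}(K)\cong M_-$.
\end{cor}

The proofs locate the dual knot, the core of the attached solid torus, with respect to an essential lamination of $M$.

\begin{defn}\label{def:pinned}
Let $\overline V$ be a solid torus and let $d$ be a union of parallel essential curves on $\bdry\overline V$ that meets a meridian minimally in $m\geq1$ points. We call $V=\overline V-d$ an {\em ideal $m$-gon bundle}. A {\em core} of $V$ is a core of $\overline V$, and a {\em cusp curve} of $V$ is a component of $d$ pushed into the interior.

A knot $J$ in a closed $3$-manifold is {\em pinned} if some essential lamination has a closed complementary region that is an ideal $m$-gon bundle with $m\geq3$ and with $J$ as a core.
\end{defn}

Theorem~\ref{thm:main} rests on the next two statements, which are proved in sections~\ref{sec:pinned} and~\ref{sec:lamination}.

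\begin{thm}\label{thm:pinned}
A closed, orientable, hyperbolic $3$-manifold contains only finitely many pinned hyperbolic knots, up to isotopy.
\end{thm}

\begin{thm}\label{thm:lamination}
Let $X$ be the exterior of a hyperbolic knot in $S^3$, with meridian $\mu$ and longitude $\lambda$. There are a lamination $\Lambda$ in the interior of $X$ and a multicurve $d=a\mu+b\lambda$ on $\bdry X$, with $a\geq1$ and $|b|\leq1$, such that the following hold for each slope $\sigma$.
\begin{itemize}
\item[(1).] If $\Delta(d,\sigma)\geq2$, then $\Lambda$ is essential in the Dehn filling $X(\sigma)$.
\item[(2).] If $\Delta(d,\sigma)\geq3$, then the dual knot in $X(\sigma)$ is pinned.
\end{itemize}
\end{thm}

\begin{remark}
Theorem~\ref{thm:pinned} is a version for laminations of Li's theorem that a closed atoroidal manifold has finitely many links of singular orbits of pseudo-Anosov flows \cite[Theorem A]{li}. As in her proof, we use Gabai's Kneser normal form \cite{gabai:kneser} to control the cusp curve and then recover the knot from this cable of it. The idea of approaching the surgery problem through the degeneracy locus is due to Zung \cite{zung}.
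\end{remark}

\begin{remark}
The essential point of Theorem~\ref{thm:lamination} is that $a\neq0$. Every slope $1/q$ meets $\lambda$ once, so a lamination with $d=\lambda$ would say nothing about these surgeries. For fibered knots the theorem is due to Gabai and Oertel \cite{go}. In general it belongs with the work of Gabai and Mosher on laminations and flows transverse to finite depth foliations \cite{mosher}. That work is only partly written, and we do not use it. We apply Calegari's construction of transverse laminations \cite{calegari} equivariantly to a finite cover of an orbifold filling of $X$.
\end{remark}

\begin{remark}
We do not settle the question for $|q|=2$ or $3$, nor for satellite knots. Remark~\ref{rem:left} lists the degeneracy loci that our argument misses when $|q|=2$ or $3$.
\end{remark}

\section{Bounding the Number of Pinned Knots}\label{sec:pinned}

\subsection{Slopes and fillings}
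We identify a family of parallel essential curves on a torus with the homology class, up to sign, that it has when coherently oriented. Write $\Delta(\cdot,\cdot)$ for the minimal geometric intersection number of two such families. Thus $\Delta(a\mu+b\lambda,\,p\mu+q\lambda)=|aq-bp|$. If $X$ has torus boundary, $X(\sigma)$ is its Dehn filling along the slope $\sigma$. A knot is {\em hyperbolic} if the interior of its exterior has a complete hyperbolic metric of finite volume.

\subsection{Laminations and branched surfaces}\label{sec:basics}
We follow the terminology of \cite{go}. A {\em closed complementary region} of a lamination is the completion, in the path metric, of a component of its complement. A lamination in a closed orientable $3$-manifold is {\em essential} if
\begin{itemize}
\item no leaf is a sphere or a torus bounding a solid torus; and
\item each closed complementary region is irreducible, and its boundary is incompressible and end-incompressible.
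\end{itemize}
An ideal $m$-gon bundle satisfies the second condition exactly when $m\geq2$. A closed manifold with an essential lamination has universal cover $\R^3$ \cite[Theorem 6.1]{go}.

Replacing leaves by the boundaries of $I$-bundles over them keeps a lamination essential and does not alter the complementary regions already present. In this way any essential lamination may be made nowhere dense. In the same way, when a branched surface $B$ fully carries $\Lambda$, we may arrange that the horizontal boundary $\bdry_h\nbhd(B)$ of its fibered neighborhood lies in $\Lambda$. The vertical boundary $\bdry_v\nbhd(B)$ is a finite union of annuli.

\begin{thm}[{Gabai \cite[Theorem 6.5]{gabai:kneser}}]\label{thm:kneser}
In a closed, orientable, atoroidal $3$-manifold there are finitely many branched surfaces such that each nowhere dense essential lamination is carried, up to isotopy, by one of them.
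\end{thm}

A lamination carried by $B$ is fully carried by the union of the sectors that it passes over. So, after enlarging the finite list, we may read ``fully carried'' in this statement.

\subsection{Cusp curves}

\begin{lemma}\label{lem:vertical}
Let $\Lambda$ be fully carried by $B$, with $\bdry_h\nbhd(B)\subset\Lambda$. Let $V$ be a closed complementary region of $\Lambda$ that is an ideal $m$-gon bundle with $m\geq3$. Then a cusp curve of $V$ is isotopic to the core of a component of $\bdry_v\nbhd(B)$.
\end{lemma}

\begin{proof}
Let $E$ be the part of $V$ in $\nbhd(B)$. It is an $I$-bundle whose $\bdry I$-subbundle lies in $\bdry V$, and the closure of $V-E$ is compact. The frontier $\calA$ of $E$ in $V$ is a union of components of $\bdry_v\nbhd(B)$, each properly embedded in $V$. The components of $\bdry V$ are open annuli whose cores are isotopic to cusp curves. So we are done if some curve of $\bdry\calA$ is essential in $\bdry V$.

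Assume then that every curve of $\bdry\calA$ bounds a disk in $\bdry V$. For each component $L$ of $\bdry V$, let $L^0$ be $L$ with the interiors of all these disks removed. The surfaces $L^0$ are connected, and they are the only non-compact pieces of $\bdry V$ cut along $\bdry\calA$. In particular they lie in $E$.

Let $E_0$ be a component of $E$ that contains one of them. The base of $E_0$ is non-compact. Hence so is each component of its $\bdry I$-subbundle, which must therefore be one of the $L^0$. It follows that, for each annulus $A$ in the frontier of $E_0$, the two curves of $\bdry A$ bound outermost disks $D$ and $D'$. These disks are distinct and so disjoint. Since $V$ is irreducible, the sphere $A\cup D\cup D'$ bounds a ball. Since $E_0$ is non-compact, this ball is on the side of $A$ away from $E_0$.

Extend the $I$-bundle structure of $E_0$ over each such ball. The resulting $I$-bundle has empty frontier and so is all of $V$. Thus the universal cover of $V$ has two boundary components. But the universal cover of an ideal $m$-gon bundle has $m\geq3$ boundary components, a contradiction.
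\end{proof}

\begin{lemma}\label{lem:cable}
Let $c$ be a knot in a closed, orientable $3$-manifold $M$. Up to isotopy there is at most one hyperbolic knot $J$ such that $c$ is isotopic to an essential, non-meridional curve on $\bdry\nbhd(J)$.
\end{lemma}

\begin{proof}
Let $J$ be such a knot, and let $c$ run $w\geq1$ times along $J$. If $w=1$, then $c$ is isotopic to $J$ and is hyperbolic. If $w\geq2$, then the exterior of $c$ is the union of the exterior of $J$ and a cable space, and this is its canonical torus decomposition. In that case $c$ is not hyperbolic, and $J$ is the core of the solid torus containing $c$ that is bounded by the unique decomposing torus. In either case $c$ determines $J$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pinned}}

\begin{thmpinned}
A closed, orientable, hyperbolic $3$-manifold contains only finitely many pinned hyperbolic knots, up to isotopy.
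\end{thmpinned}

\begin{proof}
Let $\calB$ be the enlarged finite list of Theorem~\ref{thm:kneser}. Let $J$ be a pinned hyperbolic knot, with lamination $\Lambda$ and complementary region $V$ as in Definition~\ref{def:pinned}. By section~\ref{sec:basics}, after an ambient isotopy we may assume that some $B\in\calB$ fully carries $\Lambda$ and that $\bdry_h\nbhd(B)\subset\Lambda$.

A cusp curve of $V$ is isotopic to an essential, non-meridional curve on $\bdry\nbhd(J)$. By Lemma~\ref{lem:vertical} it is also isotopic to the core of a component of $\bdry_v\nbhd(B)$. By Lemma~\ref{lem:cable} that component determines $J$. Hence there are at most $\sum_{B\in\calB}|\bdry_v\nbhd(B)|$ pinned hyperbolic knots.
\end{proof}

\section{Laminations That Cross the Longitude}\label{sec:lamination}
Throughout this section $K$ is a hyperbolic knot in $S^3$ with exterior $X$, and $T=\bdry X$. Until section~\ref{sec:prooflamination} we assume that $K$ is not fibered.

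\subsection{An orbifold filling}\label{sec:orbifold}
Let $F$ be a minimal genus Seifert surface of $K$. By Theorem~3.1 of \cite{gabai:III}, $F$ is a leaf of a co-oriented taut foliation $\calF$ of $X$ that meets $T$ transversely in a foliation by circles of slope $\lambda$.

For an integer $k\geq3$, let $N$ be the product of a circle and a disk with one cone point of order $k$. Attach $N$ to $X$ so that the disks cap off the circles of $\calF\cap T$. This gives a foliated orbifold $\calO$ whose singular circle is transverse to the leaves. By Thurston's Hyperbolic Dehn Surgery Theorem \cite{thurston}, we may fix $k$ so large that $\calO$ is hyperbolic. By Selberg's Lemma, $\calO=Z/G$, where $Z$ is a closed hyperbolic manifold and $G$ is a finite group acting on $Z$ and preserving its orientation. The foliation lifts to a co-oriented taut foliation $\calG$ of $Z$. The group $G$ preserves $\calG$ and its co-orientation, and it acts freely off the preimage $\Sigma$ of the singular circle.

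Recall that a taut foliation has {\em two-sided branching} if the leaf space of its lift to the universal cover fails to be Hausdorff in both the positive and the negative direction.

\begin{lemma}\label{lem:branching}
The foliation $\calG$ has a compact leaf and has two-sided branching.
\end{lemma}

\begin{proof}
Let $\widehat F\subset\calO$ be $F$ together with its cone disk, and let $S\subset Z$ be its preimage. The components of $S$ are compact leaves of a co-oriented taut foliation, so they are incompressible and non-separating. They are permuted transitively by $G$. By Bonahon and Thurston \cite{bonahon,thurston}, either they are all fibers of fibrations over the circle or they are all quasi-Fuchsian.

Suppose they are fibers. Being disjoint, they cut $Z$ into products, and the stabilizer in $G$ of such a product preserves each of its two ends. A finite group action of this kind is conjugate to a product action \cite[Theorem 8.1]{ms}. So $\calO$ cut along $\widehat F$ is the orbifold $\widehat F\times I$. Removing a neighborhood of the singular arc shows that $X$ cut along $F$ is $F\times I$. Then $K$ is fibered, contrary to assumption.

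Thus $\calG$ has a leaf whose limit set is not the whole sphere at infinity. By Fenley \cite{fenley}, a Reebless foliation of a closed hyperbolic $3$-manifold with such a leaf has two-sided branching.
\end{proof}

\subsection{Calegari's lamination}\label{sec:calegari}
The main theorem of \cite{calegari} concerns a co-oriented taut foliation of a closed, orientable, algebraically atoroidal $3$-manifold. It says that either the foliation comes from the weak stable foliation of an Anosov flow, or it is transverse to an essential lamination that is {\em very full}: every closed complementary region is an ideal $m$-gon bundle for some $m\geq2$. The first alternative does not hold for $\calG$, which has a compact leaf.

We need to know how this lamination is made when the foliation has two-sided branching. Give $Z$ a metric in which the leaves of $\calG$ are hyperbolic \cite{candel}. Let $\widetilde\calG$ be the lift of $\calG$ to the universal cover $\widetilde Z$, and write $S^1_\infty(L)$ for the ideal boundary of a leaf $L$ of $\widetilde\calG$.
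\begin{itemize}
\item[(A).] From the leftmost sections of the bundle of circles $S^1_\infty(L)$ one forms the universal circle $S^1_\univ$, with a monotone map $\phi_L\colon S^1_\univ\to S^1_\infty(L)$ for each $L$ \cite[section 6]{cd}. It is made minimal by identifying points that no $\phi_L$ separates.
\item[(B).] For each $L$, take the points of $S^1_\univ$ at which $\phi_{L'}$ is not locally constant for some leaf $L'$ on the positive side of $L$. Take the boundary of the convex hull of this set. The closure of the union of these boundaries over all $L$ is a lamination $\Lambda_\univ$ of $S^1_\univ$.
\item[(C).] Each leaf $\ell$ of $\Lambda_\univ$ gives a {\em sheet} in $\widetilde Z$: the union of the geodesics in the leaves $L$ with endpoints $\phi_L(\ell)$, over those $L$ for which the two endpoints are distinct. The sheets are transverse to $\widetilde\calG$. They may merge, but they do not cross. Their union is closed and covers a closed set $\Lambda_\geo\subset Z$.
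\item[(D).] Pulling the sheets apart where they merge, by an arbitrarily small perturbation respecting their order in $\Lambda_\univ$, gives the very full essential lamination.
\end{itemize}
Steps (B)--(D) are carried out in \cite{calegari}.

\begin{lemma}\label{lem:equivariant}
There is a lamination $\Lambda$ in the interior of $X$ whose preimage $\Lambda_Z$ in $Z$ is a very full essential lamination.
\end{lemma}

\begin{proof}
Start with a $G$-invariant Riemannian metric on $Z$. The hyperbolic metric in the conformal class of a leaf is unique, so the metric obtained by uniformizing the leaves is again $G$-invariant. Hence the orbifold fundamental group $\Gamma$ of $\calO$ acts on $\widetilde Z$ preserving the metric, the orientation, the foliation $\widetilde\calG$, and its co-orientation.

Steps (A), (B), and (C) are defined in terms of these four structures alone. Therefore $\Gamma$ acts on $S^1_\univ$ compatibly with the maps $\phi_L$, preserves $\Lambda_\univ$, and permutes the sheets. In particular $\Lambda_\geo$ is $G$-invariant.

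Next we show that $\Lambda_\geo$ misses $\Sigma$. Suppose a sheet contains a point $x$ over $\Sigma$. Let $L$ be the leaf of $\widetilde\calG$ through $x$, so that the sheet meets $L$ in a geodesic $\gamma$ through $x$. Some $\rho\in\Gamma$ acts on $L$ as the rotation about $x$ through the angle $2\pi/k$. Since $k\geq3$, the geodesics $\gamma$ and $\rho(\gamma)$ cross at $x$. But $\rho(\gamma)$ also lies in a sheet, and sheets do not cross.

As $\Lambda_\geo$ and $\Sigma$ are compact, we may shrink $N$ so that $\Lambda_\geo$ lies over the interior of $X$. There $Z\to\calO$ is an ordinary covering map. So the sheets, together with their local order, descend to $X$. Pull them apart in $X$ and call the result $\Lambda$. The preimage of this perturbation is a perturbation as in step (D).
\end{proof}

\subsection{The peripheral region}
Let $C$ be the closed complementary region of $\Lambda$ in $X$ that contains $T$.

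\begin{lemma}\label{lem:peripheral}
There is a non-empty family $d$ of parallel essential curves on $T$ such that
\[ C\cong (T\times[0,1])-(d\times\{1\}), \qquad T=T\times\{0\}. \]
Furthermore, $\Delta(d,\lambda)\neq0$.
\end{lemma}

\begin{proof}
The orbifold $C\cup N$ is finitely covered by a closed complementary region $V$ of $\Lambda_Z$, and $V$ is an ideal $m$-gon bundle. So $\bdry C-T$ consists of finitely many open annuli. Outside a compact set, a closed complementary region of a lamination is an $I$-bundle. Here that $I$-bundle may be taken to be a union of products over half-open annuli.

Truncating these products writes $C$ as $\overline C-d$, where $\overline C$ is compact and $d$ is a family of disjoint curves on $\bdry\overline C-T$. The truncation lifts to $V$ and gives the solid torus $\overline V$ of Definition~\ref{def:pinned}, which finitely covers $\overline C\cup N$. Hence $T'=\bdry\overline C-T$ is a single torus, and $d$ is a non-empty family of parallel essential curves on $T'$. The preimage of $d$ is the family of curves removed from $\bdry\overline V$.

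Push $T'$ slightly into the interior of $C$. It is then a torus in $X$ that separates $T$ from $\Lambda$.

\begin{claim}\label{clm:incompressible}
The torus $T'$ is incompressible in $X$.
\end{claim}

\begin{proof}
Let $W$ be the side of $T'$ that contains $\Lambda$. Assume $T'$ compresses. Since $X$ is irreducible, either $W$ is a solid torus or $W$ lies in a ball.

If $W$ is a solid torus, so is each component of its preimage in $Z$. Then $Z$ is the union of one of these and $\overline V$, which is impossible for a hyperbolic manifold.

If $W$ lies in the interior of a ball, lift that ball to a ball $B\subset Z$. Then $B$ meets $\Lambda_Z$ and $\bdry B$ does not. The complementary regions of $\Lambda_Z$ are irreducible, so $\bdry B$ bounds a ball on its other side too. Then $Z=S^3$, which is again impossible.
\end{proof}

Since $X$ is hyperbolic, Claim~\ref{clm:incompressible} shows that $T'$ is parallel to $T$. So $\overline C\cong T\times[0,1]$, which is the first assertion.

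Now $\overline C\cup N$ is a copy of $N$, and $\lambda$ has order $k$ in its orbifold fundamental group. Suppose the components of $d$ had slope $\lambda$. Then the components of their preimage would have finite order in $\pi_1(\overline V)\cong\Z$, and so would be null-homotopic in $\overline V$. But these curves meet a meridian of $\overline V$ essentially. Hence $\Delta(d,\lambda)\neq0$.
\end{proof}

We call $d$ the {\em degeneracy locus} of $\Lambda$.

\subsection{Proof of Theorem~\ref{thm:lamination}}\label{sec:prooflamination}

\begin{thmlamination}
Let $X$ be the exterior of a hyperbolic knot in $S^3$, with meridian $\mu$ and longitude $\lambda$. There are a lamination $\Lambda$ in the interior of $X$ and a multicurve $d=a\mu+b\lambda$ on $\bdry X$, with $a\geq1$ and $|b|\leq1$, such that the following hold for each slope $\sigma$.
\begin{itemize}
\item[(1).] If $\Delta(d,\sigma)\geq2$, then $\Lambda$ is essential in the Dehn filling $X(\sigma)$.
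\item[(2).] If $\Delta(d,\sigma)\geq3$, then the dual knot in $X(\sigma)$ is pinned.
\end{itemize}
\end{thmlamination}

\begin{proof}
We first find $\Lambda$ with the following three properties.
\begin{itemize}
\item[(a).] No leaf is a sphere or a torus.
\item[(b).] The region $C$ containing $T$ is as in Lemma~\ref{lem:peripheral}, with $\Delta(d,\lambda)\neq0$.
\item[(c).] Every other closed complementary region is irreducible, with incompressible and end-incompressible boundary.
\end{itemize}

If $K$ is fibered, its monodromy is pseudo-Anosov, and we take the suspension of the stable lamination as in \cite[section 5]{go}. It has no compact leaves. Its complementary regions meet the fiber in ideal polygons and in one crown about the boundary. The curves $d$ are traced out by the spikes of the crown, so they cross $\lambda$ once for each spike. This gives (a)--(c).

If $K$ is not fibered, take the lamination of Lemma~\ref{lem:equivariant}. A sphere or torus leaf would be covered by such a leaf of the essential lamination $\Lambda_Z$ in the hyperbolic manifold $Z$, so (a) holds. Property (b) is Lemma~\ref{lem:peripheral}. A region other than $C$ has a finite unbranched cover that is a complementary region of $\Lambda_Z$, hence an ideal $m$-gon bundle with $m\geq2$. So it is irreducible, and a compression or end-compression of its boundary would lift to one in that cover. Thus (c) holds.

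Now let $\sigma$ be a slope and set $m=\Delta(d,\sigma)$. Filling $X$ along $\sigma$ changes only the region $C$. If $m\geq1$, then by (b) this region becomes an ideal $m$-gon bundle with the dual knot as a core. Together with (a) and (c), this proves (1) and (2).

Finally, orient $d=a\mu+b\lambda$ so that $a\geq0$. Then $a=\Delta(d,\lambda)\geq1$. Since $X(\mu)=S^3$ has no essential lamination, (1) shows that $|b|=\Delta(d,\mu)\leq1$.
\end{proof}

\section{Application to Surgeries Giving Homology Spheres}\label{sec:surgery}

\begin{lemma}\label{lem:finite}
Let $M$ be a closed $3$-manifold. Only finitely many hyperbolic knots $K$ in $S^3$ have a surgery $S^3_{1/q}(K)\cong M$, $|q|\geq3$, whose dual knot is pinned.
\end{lemma}

\begin{proof}
Assume there is such a knot. We first check that $M$ is hyperbolic. It contains an essential lamination, so it is irreducible and has infinite fundamental group. A surgery on a hyperbolic knot that contains an incompressible torus has $|q|\leq2$ \cite{gl:tori}, so $M$ contains no such torus. By geometrization, $M$ is either hyperbolic or Seifert fibered over $S^2$ with three exceptional fibers. In a Seifert fiber space of this kind, every closed complementary region of an essential lamination is an $I$-bundle \cite{brittenham}. An ideal $m$-gon bundle with $m\geq3$ is not an $I$-bundle, so $M$ is hyperbolic.

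The dual knot has the same exterior as $K$ and is therefore hyperbolic. By Theorem~\ref{thm:pinned} it lies in one of finitely many isotopy classes in $M$. So the exterior of $K$ has one of finitely many homeomorphism types, and each type determines $K$ up to mirror image \cite{gl:complements}.
\end{proof}

\begin{thmmain}
Let $M$ be a homology $3$-sphere. There are only finitely many pairs $(K,q)$ such that $K$ is a hyperbolic knot in $S^3$, $|q|\geq 4$, and $S^3_{1/q}(K)\cong M$.
\end{thmmain}

\begin{proof}
Let $(K,q)$ be such a pair, and let $d=a\mu+b\lambda$ be given by Theorem~\ref{thm:lamination}. Since $a\geq1$ and $|b|\leq1$,
\[ \Delta(d,\mu+q\lambda)=|aq-b|\geq|q|-1\geq3. \]
So the dual knot is pinned, and Lemma~\ref{lem:finite} leaves finitely many possibilities for $K$.

Fix one of them. By the Hyperbolic Dehn Surgery Theorem, $S^3_{1/q}(K)$ is hyperbolic for large $|q|$, and the length of its shortest geodesic tends to $0$ as $|q|\to\infty$. By Mostow rigidity, only finitely many $q$ give $M$.
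\end{proof}

\begin{coratoroidal}
Let $M$ be a homology $3$-sphere that contains no incompressible torus. Then only finitely many knots in $S^3$ have a $1/q$-surgery, $|q|\geq 4$, homeomorphic to $M$.
\end{coratoroidal}

\begin{proof}
By Theorem~\ref{thm:main} we need only consider non-trivial torus knots and satellite knots.

The $1/q$-surgery on the $(r,s)$-torus knot is Seifert fibered over $S^2$ with exceptional fibers of orders $|r|$, $|s|$, and $|qrs-1|$ \cite{moser}. The manifold determines these three orders, so finitely many torus knots occur.

Let $K$ be a satellite knot, and let $S$ be an essential torus in its exterior $X$. Suppose $S^3_{1/q}(K)\cong M$. Then $S$ compresses in two fillings of $X$ at distance $|q|\geq2$. By Theorem~2.0.1 of \cite{cgls}, $S$ and $\bdry X$ cobound a cable space. So $K$ is an $(r,s)$-cable with $s\geq2$ and $r\neq0$, and the fiber of the cable space has slope $rs$ on $\bdry X$. The slope $1/q$ is at distance $|qrs-1|\geq2$ from this fiber. The filled cable space is therefore Seifert fibered over the disk with two exceptional fibers, and it has incompressible boundary. Then $S$ is incompressible in $M$, a contradiction. So no satellite knot occurs.
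\end{proof}

\begin{corthirds}
Let $M_+$ and $M_-$ be homology $3$-spheres. Only finitely many hyperbolic knots $K$ in $S^3$ satisfy both $S^3_{1/3}(K)\cong M_+$ and $S^3_{-1/3}(K)\cong M_-$.
\end{corthirds}

\begin{proof}
The multicurve $d$ of Theorem~\ref{thm:lamination} meets the two slopes $3a-b$ and $3a+b$ times. One of these numbers is at least $3$, so one of the two dual knots is pinned. Apply Lemma~\ref{lem:finite} to $M_+$ and to $M_-$.
\end{proof}

\begin{remark}\label{rem:left}
Let $|q|\in\{2,3\}$, and let $\epsilon$ be the sign of $q$. Then $|aq-b|\geq3$ except in two cases: when $d=\mu+\epsilon\lambda$, and when $|q|=2$ and $d=\mu$. In both, the degeneracy locus crosses the longitude exactly once, and our argument gives no control on the dual knot.
\end{remark}

\end{document}
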